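\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\an}{{\mathrm{an}}}

\newenvironment{Proof}{\par\noindent{\sc Proof:}}%
  {\hspace*{\fill}\nobreak$\Box$\vspace{3mm}\par}
\newenvironment{ProofOf}[1]{\par\noindent{\sc Proof of #1:}}%
  {\hspace*{\fill}\nobreak$\Box$\vspace{3mm}\par}
\newenvironment{Remark}{\vspace{3mm}\par\noindent{\sc Remark:}}{\vspace{3mm}\par}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
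\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $F$ be a formally real field of finite transcendence degree over $\Q$. We show that a diagonal form of even degree over $F$ can violate the local-global principle however many variables it has, but that only boundedly many of its coefficients are responsible. Every anisotropic diagonal form becomes definite with respect to a semiordering once a bounded number of coefficients are removed, and the bound depends only on the degree and the transcendence degree. Thus the theorem of Br\"ocker, Prestel and Becker, which produces a zero of some multiple of a form, has a counterpart which produces a zero of the form itself. The same holds for function fields over $\R$.
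\end{abstract}

\title[Diagonal forms over real function fields]{A local-global principle for diagonal forms over real function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Motivation}
Fix an integer $d\ge2$ and a field $F$ of characteristic $0$. By a {\em form} we mean a diagonal form
\[ f=\langle a_1,\dots,a_s\rangle=a_1x_1^d+\dots+a_sx_s^d,\qquad a_i\in F^\times .\]
It is {\em isotropic} if it has a nontrivial zero over $F$. Over a number field a form in sufficiently many variables is isotropic unless it is definite at some real place. For quadratic forms over $\Q$ this is Meyer's theorem. In general it is proved by the circle method (see \cite{Peck}).

Over a function field there are more ways of being definite. For $d$ even, the form $\langle 1,t,u,-tu\rangle$ over $\Q(t,u)$ is indefinite for every ordering, and yet no orthogonal sum of copies of it is isotropic. One calls $f$ {\em weakly isotropic} if some orthogonal sum of copies of $f$ is isotropic. Let us call $f$ {\em locally isotropic} if it is isotropic over every real closure of $F$ and over the henselization of $F$ at every nontrivial valuation. Locally isotropic forms are weakly isotropic. This is due to Br\"ocker and Prestel for $d=2$ and to Becker in general (\cite{Becker}, see also \cite[Chapters 3 and 7]{PD}). The result holds over every field, and it gives no zero of $f$ itself. For finitely generated fields one would like to know whether the picture familiar from number fields persists.

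\begin{Question}\label{Q1}
Let $F$ be finitely generated. Is every locally isotropic form in sufficiently many variables isotropic?
\end{Question}

\begin{Question}\label{Q2}
Let $F$ be finitely generated. Is there a constant $C$ such that a form is isotropic whenever it remains weakly isotropic after the removal of any set of fewer than $C$ coefficients?
\end{Question}

Question \ref{Q2} contains some well known problems. For $d=2$ a positive answer bounds the $u$-invariant of $F$ in the sense of Elman and Lam \cite{EL}. Lieblich, Parimala and Suresh \cite{LPS} obtained such a bound for curves over totally imaginary number fields, assuming Colliot-Th\'el\`ene's conjecture on zero-cycles. If $F$ is not formally real, or if $d$ is odd, the question asks whether all forms in many variables are isotropic. Bik, Draisma and Snowden \cite[Section 2]{BDS} raise this for $k(t)$, with $k$ a totally imaginary number field or a $p$-adic field. For function fields over local fields there are positive results on quadratic forms over $p$-adic varieties \cite{Leep} and on diagonal forms over $p$-adic curves \cite{Pumplun}. Over real varieties there are positive results when the degree is odd \cite{LS} or the function field is not formally real \cite{Beraldo}. In none of these cases does positivity play a role. Our main concern is the case where it does, that of even degree over a formally real field.

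\subsection{Statement of results}
We show that the answer to question \ref{Q1} is no and that the answer to question \ref{Q2} is yes. Let $\iota(f)$ be the least number of coefficients whose removal leaves a form which is not weakly isotropic. (The empty form is not weakly isotropic.)

\begin{Theorem}\label{main}
For all $d$ and $m$ there is a constant $C=C(d,m)$ with the following property. If $F$ has transcendence degree at most $m$ over $\Q$, $\R$ or $\Q_p$, then every form $f$ of degree $d$ over $F$ with $\iota(f)\ge C$ is isotropic.
\end{Theorem}

For $d$ even, a {\em semiordering} of $F$ is a subset $S$ such that $S+S\subset S$, $F^dS\subset S$, $S\cup-S=F$ and $S\cap-S=\{0\}$. A form with all of its coefficients in $S$ is clearly anisotropic. Up to a bounded error there are no other anisotropic forms.

\begin{Theorem}[local-global principle]\label{localglobal}
Let $d$ be even, let $F$ be formally real of transcendence degree at most $m$ over $\Q$ or $\R$, and let $f$ be a form over $F$.
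\begin{enumerate}
\item If $f$ is anisotropic, then there is a semiordering $S$ of $F$ such that fewer than $C(d,m)$ coefficients of $f$ lie outside $S$.
\item If $f$ remains locally isotropic after the removal of any set of fewer than $C(d,m)$ coefficients, then $f$ is isotropic.
\end{enumerate}
\end{Theorem}

The hypothesis in (2) cannot be traded for a lower bound on the number of variables.

\begin{Theorem}\label{counter}
Let $F$ be the function field of the curve $y^2=4x^3+4x^2-12x+5$ over $\Q$. For every even $d$ there are forms of degree $d$ over $F$, in arbitrarily many variables, which are locally isotropic but not isotropic.
\end{Theorem}

Here is a typical equation to which theorem \ref{main} applies.

\begin{Corollary}\label{torsion}
Let $F$ and $C$ be as in theorem \ref{main}. Let $a_1,\dots,a_C\in F^\times$ be arbitrary and let $t_1,\dots,t_C\in F^\times$ be sums of $d$-th powers. Then $\sum a_i(x_i^d-t_iy_i^d)=0$ has a nontrivial solution in $F$.
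\end{Corollary}

As in Tsen's theorem, we look for a zero among the sections of line bundles of large degree $D$ on a model of $F$. This gives a system of equations over $\Q$. Both the number of equations and the number of variables grow with $D$, and their ratio stays bounded. Birch's theorem \cite{Birch} is of no use in this range. The theorems of Rydin Myerson \cite{RM1,RM2} need only linearly many variables, but they concern smooth or generic systems and ours are very singular. We prove the required mean value estimate using the height functions on the space of lattices introduced by Eskin, Margulis and Mozes \cite{EMM}. To solve the system over $\R$ and over $\Q_p$ we glue solutions at single points by means of peak sections. The use of boundedly many families of peak sections, with the members of each family well separated, is familiar from Donaldson's work \cite{Donaldson}. We make no attempt to find the best value of $C$, and the value we obtain is very large.

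\subsection{Organization}
Section \ref{Preliminaries} collects the results we quote. In section \ref{Models} we turn the hypothesis on $\iota(f)$ into a geometric condition on a model of $F$. Section \ref{MeanValue} proves the mean value estimate and deduces the Hasse principle for the resulting system of equations. The local solutions are constructed in section \ref{Local}. The theorems above are proved in section \ref{Application}.

\section{Preliminaries}\label{Preliminaries}

We write $e(x)=e^{2\pi ix}$. When an ample line bundle $H$ has been fixed, $L(D)$ stands for $L\otimes H^D$.

\subsection{Weak isotropy}

\begin{Lemma}\label{semi}
Let $d$ be even and $F$ formally real. If $f$ is not weakly isotropic, then its coefficients lie in a semiordering.
\end{Lemma}

\begin{Proof}
Let $T$ be the set of sums of $d$-th powers. Its nonzero elements form a group under multiplication. Consider the sets $S\supset\sum Ta_i$ with $S+S\subset S$, $TS\subset S$ and $S\cap-S=\{0\}$. By hypothesis $\sum Ta_i$ is one of them, so there is a maximal one $S$. If $x\notin-S$, then $S+Tx$ is another, and so $x\in S$.
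\end{Proof}

\begin{Lemma}\label{residue}
Let $t$ be a uniformizer of a discrete valuation on $F$ and write $f\simeq f_0\perp tf_1\perp\dots\perp t^{d-1}f_{d-1}$, where the $f_j$ have unit coefficients. Then the reductions $\bar f_j$ satisfy $\iota(f)\le\sum\iota(\bar f_j)$.
\end{Lemma}

\begin{Proof}
Remove $\iota(\bar f_j)$ coefficients from each $f_j$ so that no $\bar f_j$ is weakly isotropic. Suppose a multiple of the remaining form had a nontrivial zero. The terms of least valuation would all come from a single $f_j$, and would give a nontrivial zero of a multiple of $\bar f_j$.
\end{Proof}

\subsection{Analytic results}\label{quoted}

{\em Bergman kernels.} Let $H$ be a positive hermitian line bundle on a compact complex manifold of dimension $m$, and use the K\"ahler metric given by its first Chern form. Let $E$ be any hermitian holomorphic line bundle and let $K_D(x,y)$ be the kernel of the orthogonal projection onto $H^0(E(D))$. Then, for some $c>0$,
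\begin{equation}\label{bergman1}
|K_D(x,y)|\ll D^me^{-c\sqrt D\dist(x,y)}.
\end{equation}
Moreover, uniformly when $\sqrt D\dist(x,y)$ is bounded,
\begin{equation}\label{bergman2}
K_D(x,y)=D^m\bigl(e^{-\pi D\dist(x,y)^2/2}+o(1)\bigr)\,\tau(x,y),
\end{equation}
where $\tau$ is parallel transport along the shortest geodesic. See \cite{MM2} and \cite[Theorem 4.2.1]{MM1}.

{\em The discrete Brascamp-Lieb inequality} \cite{BCCT}. Let $\pi_i:\Z^R\to\Z^{r_i}$ be finitely many homomorphisms and let $\mu\ge1$. Suppose that $\mu\rank A\le\sum\rank\pi_i(A)$ for every subgroup $A\subset\Z^R$. Then, for all nonnegative functions $g_i$,
\begin{equation}\label{BL}
\sum_{y\in\Z^R}\prod_ig_i(\pi_iy)^{1/\mu}\ll\prod_i\Bigl(\sum_{z\in\Z^{r_i}}g_i(z)\Bigr)^{1/\mu}.
\end{equation}

{\em Weyl's inequality} (see \cite{ACK}). Let $\Phi:\Z^n\to\Z^R$ be given by linearly independent homogeneous polynomials of degree $d$, and let $w$ be smooth with compact support. Put
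\begin{equation}\label{defS}
S(\alpha)=P^{-n}\sum_{x\in\Z^n}w(x/P)e(\alpha\cdot\Phi(x)).
\end{equation}
For every $\eta>0$ there is a $\delta>0$ such that $S(\alpha)\ll P^{-\delta}$ unless $\alpha$ lies within $P^{\eta-d}$ of a rational vector with denominator at most $P^\eta$. Furthermore, for $a/q$ in lowest terms and $\beta\in\R^R$,
\begin{equation}\label{weyl}
\begin{split}
S_{a/q}&:=q^{-n}\sum_{x\bmod q}e(a\cdot\Phi(x)/q)\ll q^{-\delta},\\
I(\beta)&:=\int w(x)e(\beta\cdot\Phi(x))\,dx\ll(1+|\beta|)^{-\delta}.
\end{split}
\end{equation}

{\em Lattices.} For a subgroup $L$ of a lattice $\Lambda\subset\R^n$, let $|L|$ be its covolume in its span, with $|0|=1$. Then $|L\cap L'|\,|L+L'|\le|L|\,|L'|$. Let $\hgt_j(\Lambda)$ be the maximum of $|L|^{-1}$ over the subgroups of rank $j$, and put $\hgt=\max_j\hgt_j$. Every unit ball contains $O(\hgt(\Lambda))$ points of $\Lambda$. See \cite{EMM}.

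\subsection{Valued fields}
A field of transcendence degree $m$ over a $C_1$ field is $C_{m+1}$ (Lang and Nagata). A system of $R$ homogeneous polynomials of degree $d$ over $\Z_p$ in more than $dp^tR$ variables has a primitive zero modulo $p^t$ \cite{Schanuel}. Given a nonprincipal ultrafilter on the primes, let $k_0$ be the ultraproduct of the $\F_p$. Then the ultraproduct of the $\Q_p$ and $k_0((\pi))$ are elementarily equivalent valued fields \cite{AK}.

Let $X$ be projective over a complete valued field $k$. The Berkovich space $X^\an$ consists of the points $z\in X$ together with an absolute value on $k(z)$ extending that of $k$. It is compact and Hausdorff. For $k=\R$ it is $X(\C)$ modulo conjugation. In a commutative Banach ring, $\lim\|u^j\|^{1/j}$ is the maximum of $\chi(u)$ over the bounded multiplicative seminorms $\chi$. See \cite[Chapters 1 and 3]{Berkovich}.

\section{Models}\label{Models}

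Let $k$ be $\Q$, $\R$ or $\Q_p$, and let $F/k$ be finitely generated of transcendence degree $m\ge1$.

\begin{Definition}
Let $f=\langle a_1,\dots,a_s\rangle$ be a form over $F$.
\begin{enumerate}
\item A {\em model} of $f$ is a smooth projective integral $k$-scheme $X$ with function field $F$, together with invertible subsheaves $L_1,\dots,L_s,M$ of the constant sheaf $F$ such that $a_iL_i^d\subset M$.
\item The index $i$ is {\em active} at $z\in X$ if $a_iL_i^d=M$ near $z$.
\item The model has {\em depth $\mu$} if at least $\mu$ indices are active at every point and, when $d$ is even, at least $\mu$ active indices have each sign at every real point.
\end{enumerate}
\end{Definition}

The sign in (3) is that of $a_il_i^d/l$, for local generators $l_i$ of $L_i$ and $l$ of $M$. The condition does not depend on these choices. It is empty for $k=\Q_p$.

\begin{Proposition}\label{model}
If $\iota(f)\ge\mu d^m$, then $f$ has a model of depth $\mu$.
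\end{Proposition}

\begin{Proof}
Choose a smooth projective $X_0$ with function field $F$ on which the divisors of the $a_i$ are supported in a strict normal crossings divisor. This divisor partitions $X_0$ into smooth irreducible locally closed strata. The closure of a stratum is smooth and is a union of strata.

Let $Z$ be a stratum. Put $i$ and $j$ in the same {\em $Z$-class} if $a_i/a_j$ has order divisible by $d$ along every component of the divisor containing $Z$. Then $a_i/a_j$ is a unit times a $d$-th power near every point of $Z$. Given a $Z$-class $c$ and $j\in c$, the restrictions to $Z$ of these units, for $i\in c$, are the coefficients of a form $f_c$ over $k(Z)$. It is well defined up to isomorphism and scaling. Call $c$ {\em good} if $\iota(f_c)\ge\mu d^{\dim Z}$. The open stratum has a single class, which is good.

If $Z'$ is a stratum of codimension one in $\bar Z$, then the reductions of $f_c$ along $Z'$ are the forms $f_{c'}$, for the $Z'$-classes $c'\subset c$. By lemma \ref{residue}, if $c$ is good then so is some $c'$. Iterating, we find that
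\begin{equation}\label{refine}
\text{if $Z'\subset\bar Z$, then every good $Z$-class contains a good $Z'$-class.}
\end{equation}

We now construct a smooth projective $X$, a birational morphism $X\to X_0$ and an invertible $M\subset F$ with the following property. At each point over a stratum $Z$, the sheaf $M$ is generated by an element $a_jy^d$ with $j$ in a good $Z$-class. We treat the strata one at a time in order of decreasing dimension, beginning with $X=X_0$ and $M=\mathcal O$. The property is preserved under pullback.

Let $Z$ be the next stratum, and let $U$ be the union of the strata whose closure contains $Z$. This is an open set, and the strata in $U\setminus Z$ have been treated. Let $L_i$ be the largest invertible subsheaf of $F$ with $a_iL_i^d\subset M$. Put $M'=\sum a_iL_i^d$, where $i$ runs over the members of the good $Z$-classes. Over a treated stratum the index $j$ may be replaced by any other member of its class. So \eqref{refine} shows that $M'=M$ over $U\setminus Z$. Over $U$ the ideal $M'M^{-1}$ therefore defines a subscheme lying over $Z$. Let $\mathcal J$ be the ideal of its closure in $X$. It is trivial over the treated strata. Pass to a smooth model on which $\mathcal J$ becomes invertible and replace $M$ by $\mathcal JM$. Over $Z$ this sheaf is both invertible and the sum of the $a_iL_i^d$ above, so locally it equals one of them. This completes the construction.

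With the final $X$ and $M$, define the $L_i$ as before. At a point over $Z$ all members of some good $Z$-class $c$ are active, and $|c|\ge\iota(f_c)\ge\mu$. Suppose that the point is real and $d$ is even, and let $z\in Z(\R)$ be its image. Since $Z$ is smooth, $k(Z)$ has an ordering in which every unit at $z$ has the sign of its value at $z$. A form which is definite for this ordering is not weakly isotropic. Hence each sign occurs at least $\iota(f_c)$ times in $c$.
\end{Proof}

Fix a model and an ample invertible subsheaf $H\subset F$. For $D\ge1$ put
\[ V_i=H^0(X,L_i(D)),\qquad W=H^0(X,M(dD)).\]
The form $f$ restricts to a homogeneous polynomial map of $k$-vector spaces
\[ \Phi_D:\bigoplus V_i\to W,\qquad \Phi_D(x)=\sum a_ix_i^d .\]
A zero of $\Phi_D$ is {\em nonsingular} if the differential of $\Phi_D$ is surjective there.

\section{A mean value estimate}\label{MeanValue}

In this section $k=\Q$. Our goal is the following.

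\begin{Theorem}\label{hasse}
There is a constant $\mu_0=\mu_0(d,m)$ such that, for every model of depth $\mu_0$, the following holds for all large $D$. If $\Phi_D$ has a nonsingular zero over $\R$ and over every $\Q_p$, then it has a nontrivial zero over $\Q$.
\end{Theorem}

Implied constants below may depend on the model, on $D$ and on $\varepsilon$. What matters is that the exponents $\sigma$ depend only on $d$ and $m$.

\subsection{Balanced spaces of matrices}
Let $\cA$ be a space of linear maps between two Euclidean spaces, with an orthonormal basis $A_1,\dots,A_r$ for the inner product $\Tr(A^TB)$. We call $\cA$ {\em $\kappa$-balanced} if all eigenvalues of $\sum A_j^TA_j$ and of $\sum A_jA_j^T$ are at most $\kappa$. These two operators are the partial traces of the orthogonal projection onto $\cA$, so they do not depend on the basis.

Let $L$ be a line bundle on $X$ and put $V^{(a)}=H^0(X,L(D)^a)\otimes\R$. A linear form $\alpha$ on $V^{(a+1)}$ defines a map $A_\alpha:V^{(a)}\to V^{(1)*}$ by $A_\alpha(x)(y)=\alpha(xy)$.

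\begin{Lemma}\label{balanced}
Let $1\le a<d$ and $\kappa=2d^m$. For large $D$ the multiplication map $V^{(a)}\otimes V^{(1)}\to V^{(a+1)}$ is surjective, and the $A_\alpha$ form a $\kappa$-balanced space for suitable inner products.
\end{Lemma}

\begin{Proof}
Choose metrics on $H$ and $L$ over $X(\C)$ which are invariant under conjugation, the first of them positive, and use the $L^2$ inner products. We may then extend scalars to $\C$. Let $K^{(a)}$ be the Bergman kernel of $V^{(a)}$ and let $B$ be the multiplication map. The operator $BB^*$ on $V^{(a+1)}$ has kernel $K^{(a)}K^{(1)}$. Put $\gamma=(a/(a+1))^m$. By \eqref{bergman1} and \eqref{bergman2}, uniformly in $x$,
\[ \int\bigl|K^{(a)}(x,y)K^{(1)}(x,y)-\gamma D^mK^{(a+1)}(x,y)\bigr|\,dy=o(D^m).\]
Schur's test gives $BB^*=\gamma D^m(1+o(1))$ in operator norm. (Results of this kind are due to Finski \cite{Finski}.) So $B$ is surjective, and the projection $\Pi=B^*(BB^*)^{-1}B$ satisfies $\Pi\le(1+o(1))\gamma^{-1}D^{-m}B^*B$. The image of $\Pi$ corresponds to the space of the $A_\alpha$.

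The partial trace of $B^*B$ over $V^{(1)}$ is the hermitian form $u\mapsto\int|u|^2K^{(1)}(x,x)$ on $V^{(a)}$, so it has norm $(1+o(1))D^m$. In the same way the other partial trace has norm $(1+o(1))(aD)^m$. Both partial traces of $\Pi$ are therefore at most $(a+1)^m+o(1)$.
\end{Proof}

Put $J(A)=\det(1+A^TA)^{1/2}$. Its square is the sum of the squares of all minors of $A$, including the empty one. It follows that $J(A+B)\ll J(A)J(B)$.

\begin{Lemma}\label{integral}
If $\cA$ is $\kappa$-balanced, then $\int_\cA J(A)^{-2\kappa}\,dA$ is finite.
\end{Lemma}

\begin{Proof}
Sending $A$ to its graph embeds $\cA$ in a Grassmannian. The image is a semialgebraic subset of a compact real algebraic manifold, so it has finite volume in its own dimension. The invariant metric pulls back at $A$ to the quadratic form $B\mapsto\Tr(B^TG'BG)$, where $G=(1+A^TA)^{-1}$ and $G'=(1+AA^T)^{-1}$. Choose an orthonormal basis $A_j$ of $\cA$ which diagonalizes this form. By concavity of the logarithm,
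\begin{align*}
\sum_j\log\Tr(A_j^TG'A_jG)&\ge\sum_j\bigl(\Tr(A_j^TA_j\log G)+\Tr(A_jA_j^T\log G')\bigr)\\
&\ge\kappa(\log\det G+\log\det G').
\end{align*}
The second step uses $\log G\le0$ and $\log G'\le0$. As $\det G=\det G'=J(A)^{-2}$, the volume density is at least $J(A)^{-2\kappa}$.
\end{Proof}

\subsection{Heights of lattices}
Let $\cA\subset\Hom(\R^{n_1},\R^{n_2})$ be $\kappa$-balanced of dimension $r$, let $a\ge1$ be an integer, and put $n=n_1+n_2$. Define maps of $\R^{n_1}\oplus\R^{n_2}$ and exponents by
\begin{gather*}
u_A(x,z)=(x,Ax+z),\qquad g_t(x,z)=(t^{-a}x,tz),\\
\sigma=2\kappa(a+1),\qquad\gamma=\sigma an_1-(a+1)r.
\end{gather*}

\begin{Lemma}\label{onestep}
Let $\cB\subset\cA$ be compact. Uniformly for $t\ge1$ and nonzero decomposable $w\in\bigwedge^j\R^n$, $0\le j\le n$, we have
\[ \int_\cB\Bigl(\frac{|w|}{|g_tu_Aw|}\Bigr)^\sigma dA\ll t^\gamma.\]
\end{Lemma}

\begin{Proof}
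Put $\phi(A)=t^{an_1}|g_tu_Aw|/|w|$ and let $A_0$ minimize $\phi$ on $\cB$. Replacing $w$ by $u_{A_0}w$ and $\cB$ by $\cB-A_0$ changes $\phi$ by a bounded constant factor. So we may assume that $\phi(0)\le\phi(A)$ on $\cB$, and that $|w|=1$.

Write $w$ as the product of orthonormal vectors whose projections to $\R^{n_1}$ are orthogonal. Their projections to $\R^{n_2}$ are then orthogonal too. Let $w'$ be the product of those vectors $(x,z)$ among them with $|z|\le|x|$, say $j'$ in number. Let $B$ be the linear map which sends each such $x$ to the corresponding $z$ and kills the orthogonal complement of their span. It has operator norm at most $1$. The images of our vectors under $g_t$ are orthogonal, so
\[ \phi(0)\asymp\Delta\,J(t^{a+1}B),\qquad\text{where }\Delta=t^{a(n_1-j')+(j-j')}.\]
Let $w_0$ be a unit multivector representing the graph of $B$. Both $w$ and $w_0$ are multiples of $w'$. The map $h=g_tu_A$ satisfies $\|h\|\ll t$ and $\|h^{-1}\|\ll t^a$, so
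\[ |hw|\gg t^{-a(j-j')}|hw'|\gg t^{-a(j-j')-(n_1-j')}|hw_0|\ge\Delta^{-a}|hw_0|.\]
Since $t^{an_1}|hw_0|\asymp J(t^{a+1}(A+B))$, we obtain
\[ J(t^{a+1}A)\ll J(t^{a+1}(A+B))\,J(t^{a+1}B)\ll\phi(A)\phi(0)^a\le\phi(A)^{a+1}.\]
By lemma \ref{integral}, $\int_\cB\phi^{-\sigma}\ll\int_\cA J(t^{a+1}A)^{-2\kappa}dA\ll t^{-(a+1)r}$.
\end{Proof}

The next argument follows \cite[Section 5]{EMM}.

\begin{Proposition}\label{heights}
Let $\Lambda\subset\R^n$ be a lattice which is preserved by $u_A$ for all $A$ in some lattice of $\cA$. Let $\cB$ be a fundamental parallelepiped for the latter. Then
\[ \int_\cB\hgt(g_Pu_A\Lambda)^\sigma\,dA\ll P^{\gamma+\varepsilon}\qquad(P\ge1).\]
\end{Proposition}

\begin{Proof}
Fix $t>1$. Choose $\omega\ge1$ such that the maps $h=g_tu_A$, for $A\in\cB$, change the lengths of multivectors by a factor of at most $\omega$. For any lattice $\Lambda'$ put
\[ b_j(\Lambda')=\omega^{-2j(n-j)}\hgt_j(\Lambda'),\qquad b(\Lambda')=\max_jb_j(\Lambda').\]
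Let $L_j\subset\Lambda'$ attain $\hgt_j(\Lambda')$. We claim that, for all such $h$,
\begin{equation}\label{contraction}
b(h\Lambda')\le b(\Lambda')\max_j\frac{|L_j|}{|hL_j|}.
\end{equation}
Let $hL$ attain $\hgt_j(h\Lambda')$. If $L=L_j$ the required bound for $b_j(h\Lambda')$ is clear. Otherwise $L\cap L_j$ has rank $j-l$ with $l\ge1$, because both subgroups are primitive. Since $|L|\le\omega^2|L_j|$, we have
\[ b_j(\Lambda')^2\le\omega^{2-4l^2}b_{j-l}(\Lambda')b_{j+l}(\Lambda')\le\omega^{-2}b(\Lambda')^2.\]
So $b_j(h\Lambda')\le\omega b_j(\Lambda')\le b(\Lambda')$. As the term $j=0$ in the maximum equals $1$, this proves \eqref{contraction}.

Lemma \ref{onestep} now gives $\int_\cB b(g_tu_A\Lambda')^\sigma dA\le ct^\gamma b(\Lambda')^\sigma$, with $c$ independent of $t$ and $\Lambda'$. We apply this $N$ times. One has
\[ (g_tu_{A_N})\cdots(g_tu_{A_1})=g_{t^N}u_A,\qquad A=A_1+t^{-(a+1)}A_2+\cdots,\]
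and $b(g_{t^N}u_A\Lambda)$ is periodic in $A$. Hence $\int_\cB b(g_{t^N}u_A\Lambda)^\sigma dA\ll c^Nt^{N\gamma}$. Choose $t$ with $c\le t^\varepsilon$. The result follows, since $b\asymp\hgt$ and $P$ is within a factor $t$ of some $t^N$.
\end{Proof}

\subsection{Exponential sums}
We return to the spaces $V^{(a)}$, with $D$ large, and put $r_a=\dim V^{(a)}$. Choose lattices $\Lambda_a\subset H^0(X,L(D)^a)$ with $\Lambda_a\Lambda_1\subset\Lambda_{a+1}$, and identify $\Lambda_1$ with $\Z^{r_1}$. For an integer $P\ge1$ let $\nu$ be the law of $y-y'$, where $y$ and $y'$ are independent and uniform on $\{1,\dots,P\}^{r_1}$. Its Fourier transform satisfies
\[ 0\le\hat\nu(\beta)\ll\prod_j\bigl(1+P\dist(\beta_j,\Z)\bigr)^{-2}.\]
For $\alpha\in\Hom(\Lambda_a,\R/\Z)$ put $T_a(\alpha)=\EE\,e(\alpha(x_1\cdots x_a))$, where the $x_j$ are independent with law $\nu$. Then $0\le T_a\le1$.

\begin{Lemma}\label{products}
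For $1\le a\le d$ there is an integer $\sigma_a=\sigma_a(d,m)$ such that $\int T_a^{\sigma_a}\ll P^{-ar_a+\varepsilon}$.
\end{Lemma}

\begin{Proof}
We have $\int T_1=\nu(0)=P^{-r_1}$. Assume the result for some $a<d$. Let $\rho$ be the law of a sum of $\sigma_a$ independent products $x_1\cdots x_a$. It is supported on vectors $v\in\Lambda_a$ with $|v|\ll P^a$, and $\rho(v)\le\int T_a^{\sigma_a}$. By Jensen's inequality,
\begin{align*}
T_{a+1}(\alpha)^{\sigma_a}&\le\EE_x\,T_a(\alpha(x\,\cdot))^{\sigma_a}=\sum_v\rho(v)\hat\nu(A_\alpha v)\\
&\ll P^{-ar_a+\varepsilon}\sum_{|v|\ll P^a}\hat\nu(A_\alpha v).
\end{align*}
Put $\Lambda=\Lambda_a\oplus\Lambda_1^*$. Counting the points of $g_Pu_{A_\alpha}\Lambda$ in each unit cube, and using the decay of $\hat\nu$, we see that the last sum is $O(\hgt(g_Pu_{A_\alpha}\Lambda))$. Lemma \ref{balanced} and proposition \ref{heights} give the result with $\sigma_{a+1}=2\kappa(a+1)\sigma_a$.
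\end{Proof}

Apply this with $L=L_i$ for each $i$, and write $\Lambda_{i,a}$ and $T_{i,a}$ for the resulting lattices and functions. Choose a lattice in $W$ containing all the $a_i\Lambda_{i,d}$. In terms of bases, $\Phi_D$ becomes a map $\Z^n\to\Z^R$, where now $n=\sum\dim V_i$ and $R=\dim W$. Let $w_i\ge0$ be a smooth compactly supported function on $V_i\otimes\R$ with $w_i(0)>0$. Define $S(\alpha)$ by \eqref{defS} with $w=\prod w_i$, so that $S=\prod S_i$.

\begin{Proposition}\label{meanvalue}
Suppose that the model has depth $\mu=2^{d+1}\sigma_d$ and that $D$ is large. Then the components of $\Phi_D$ are linearly independent, and
\[ \int_{[0,1]^R}|S(\alpha)|^{1/2}\,d\alpha\ll P^{-dR+\varepsilon}.\]
\end{Proposition}

\begin{Proof}
Let $\pi_i:\Z^R\to\Lambda_{i,d}^*$ be the transpose of multiplication by $d!\,a_i$. Choose a $\mu\times s$ integer matrix $(\lambda_{ji})$ with no vanishing $\mu\times\mu$ minor. The map of sheaves
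\[ \bigoplus L_i^d\to M^{\oplus\mu},\qquad(v_i)\mapsto\Bigl(\sum_i\lambda_{ji}a_iv_i\Bigr)_j\]
is surjective, since $\mu$ indices are active at each point. After twisting by $H^{dD}$ it is surjective on global sections. By lemma \ref{balanced} the $d$-th powers span $H^0(L_i(D)^d)$, so the values of $\Phi_D$ span $W$. This is the first assertion. Dually, the map $(\alpha_j)_j\mapsto(\pi_i(\sum_j\lambda_{ji}\alpha_j))_i$ is injective. For a subgroup $A\subset\Z^R$ it sends $A^\mu$ into $\bigoplus\pi_i(A)$. So the hypothesis of \eqref{BL} holds.

Next we perform Weyl differencing. In $S_i(\alpha)$ replace $x$ by $x+y_1+\dots+y_d$, average over $y_j\in\{1,\dots,P\}^{\dim V_i}$, and write $w_i$ as a Fourier integral. For fixed $x$ the phase is $(\pi_i\alpha)(y_1\cdots y_d)$ plus terms each of which omits some $y_j$. Applying the Cauchy-Schwarz inequality once for each $j$ gives
\[ |S_i(\alpha)|\ll T_{i,d}(\pi_i\alpha)^{2^{-d}}.\]
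Thus $|S|^{1/2}\ll\prod U_i(\pi_i\alpha)^{1/\mu}$, where $U_i=T_{i,d}^{\sigma_d}$.

Put $Q=P^d$ and $r_i=\rank\Lambda_{i,d}$. The Fourier coefficients of $U_i$ are supported in a ball of radius $O(Q)$, and by lemma \ref{products} they are $O(Q^{-r_i}P^\varepsilon)$. Only $O(1)$ frequencies in this ball are divisible by $Q$. So, uniformly in $\beta$,
\[ \sum_{z\bmod Q}U_i\bigl((z+\beta)/Q\bigr)\ll P^\varepsilon.\]
Write $\alpha=(y+\beta)/Q$ with $y\in\{0,\dots,Q-1\}^R$ and $\beta\in[0,1]^R$. As $|\pi_iy|\ll Q$, we may apply \eqref{BL} to the functions $U_i((z+\pi_i\beta)/Q)$ cut off to $|z|\ll Q$. The sum over $y$ is then $O(P^\varepsilon)$. Integrating over $\beta$ finishes the proof.
\end{Proof}

\begin{ProofOf}{Theorem \ref{hasse}}
Take $\mu_0\ge2^{d+1}\sigma_d$ with $\mu_0>d^{m+1}$. Since $n/R\to s/d^m$ as $D\to\infty$, and $s\ge\mu_0$, we have $n>dR$ for large $D$.

Let $Q$ be a large integer and put $P=Q^{4R+4}$. The major arcs consist of the points $\alpha=a/q+\beta P^{-d}$ with $q\le Q$ and $|\beta|\le Q$. They are disjoint, and on them $S(\alpha)=S_{a/q}I(\beta)+O(Q^2/P)$. Restricting the integral in proposition \ref{meanvalue} to these arcs gives
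\[ \Bigl(\sum_{q\le Q}\sum_a|S_{a/q}|^{1/2}\Bigr)\Bigl(\int_{|\beta|\le Q}|I(\beta)|^{1/2}d\beta\Bigr)\ll Q^\varepsilon.\]
Each factor is $\gg1$, so each is $O(Q^\varepsilon)$. By \eqref{weyl} and a dyadic decomposition, the singular series $\mathfrak S=\sum S_{a/q}$ and the singular integral $\mathfrak I=\int I(\beta)\,d\beta$ converge absolutely.

Off the major arcs $|S|\ll P^{-\delta/2}|S|^{1/2}$. By proposition \ref{meanvalue} this region contributes $o(P^{-dR})$ to $\int S$. Therefore
\[ \sum_{\Phi_D(x)=0}w(x/P)=(\mathfrak S\mathfrak I+o(1))P^{n-dR}.\]
Given absolute convergence, $\mathfrak S$ is the product of the $p$-adic densities and $\mathfrak I$ is the real density. Nonsingular local zeros make both positive, as in \cite{Birch}. So the sum is unbounded, and there are zeros other than $x=0$.
\end{ProofOf}

\section{Local solubility}\label{Local}

In this section $k$ is $\R$, or $\Q_p$, or $k_0((\pi))$ for a $C_1$ field $k_0$ of characteristic $0$. In the last two cases a uniformizer is given absolute value $1/2$. We work with a model over $k$ or with the base change to $k$ of a model over $\Q$, so $X$ need not be connected. Put
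\[ \rho=1/(2d^2),\qquad q=2m+1.\]

\subsection{Solutions at a point}

\begin{Lemma}\label{pointwise}
There is a constant $s_0=s_0(d,m)\ge2$ with the following property. Let $k$ be nonarchimedean. Let $E/k$ be finitely generated of transcendence degree at most $m$, with an absolute value extending that of $k$. Then for any $a_1,\dots,a_{s_0}\in E^\times$ there are $x_i\in E$ with
\[ \Bigl|\sum a_ix_i^d\Bigr|<\frac\rho2\max|a_ix_i^d|.\]
\end{Lemma}

\begin{Proof}
Suppose first that $d$ is invertible in the residue field. The value group of $E$ has rational rank at most $m+1$, so it has at most $d^{m+1}$ classes modulo $d$. The residue field is $C_{m+1}$. If $s_0>d^{2m+2}$, then after scaling more than $d^{m+1}$ of the $a_i$ are units. The reduction of this subform has a nontrivial zero, which is nonsingular. Newton's method improves it to any desired accuracy.

Otherwise $k=\Q_p$ with $p\mid d$. There are nonzero finite dimensional subspaces $V,W\subset E$ with $a_iV^d\subset W$ for all $i$ and $\dim W\le2d^m\dim V$. For $V$ one can take the sections of a large multiple of an ample divisor. Consider the $\Z_p$-lattices
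\[ \Lambda_i=\{x\in V:|a_ix^d|\le1\},\qquad\Lambda=\{w\in W:|w|\le1\}.\]
The form gives a map $\bigoplus\Lambda_i\to\Lambda$ with coefficients in $\Z_p$. Fix $t$ with $2^{d-t}<\rho/2$. If $s_0>2d^{m+t+1}$, this map has a primitive zero $x$ modulo $p^t$. Then $|\sum a_ix_i^d|\le2^{-t}$, while $|a_ix_i^d|>2^{-d}$ for some $i$.
\end{Proof}

A {\em block} at $\xi\in X^\an$ consists of a set $B$ of at most $s_0$ indices active at $\xi$, an index $i_B\in B$, and sections $x_i$ of $L_i$, for $i\in B$, on a Zariski neighborhood of $\xi$. We require that $b=a_{i_B}x_{i_B}^d$ generate $M$ on this neighborhood and that
\[ \sum_{i\in B}a_ix_i^d=-hb\qquad\text{with }|h(\xi)|<\rho/2.\]
Thus multiplying $x_{i_B}$ by $(1+h)^{1/d}$ gives an analytic zero near $\xi$.

If the model has depth $s_0\nu$, then every $\xi$ carries $\nu$ disjoint blocks. For nonarchimedean $k$ this follows from lemma \ref{pointwise}. For $k=\R$ we use pairs of active indices, chosen with opposite signs when $\xi$ is real and $d$ is even. This is the only place where the signs in the definition of depth are used.

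\subsection{Peak sections}
Sections $Y_I$ of a line bundle $H'$ with no common zero define a metric on $H'$ over $X^\an$ for which $\max|Y_I|=1$ everywhere.

\begin{Lemma}\label{peaks}
Suppose that for each $\xi\in X^\an$ we are given a Zariski neighborhood $U_\xi$ and a finite set $\mathcal H_\xi$ of regular functions $h$ on $U_\xi$ with $|h(\xi)|<\rho/2$. Then there are sections $Y_I$ of a power $H'$ of $H$, with no common zero and indexed by the nonempty subsets $I$ of size at most $q$ of a finite set, such that
\begin{enumerate}
\item $\sup|Y_IY_J|<1$ whenever neither of $I$ and $J$ contains the other;
\item for each $I$ there is a point $\xi(I)$ such that $\{Y_I\ne0\}\subset U_{\xi(I)}$, and $|h|<\rho$ on $\{|Y_I|=1\}$ for all $h\in\mathcal H_{\xi(I)}$.
\end{enumerate}
\end{Lemma}

\begin{Proof}
We begin with Tate's refinement of a covering by rational domains. Fix $c\in k$ with $\rho/2\le|c|^{-1}<\rho$. For each $\xi$ choose a section $g_\xi$ of a very ample power of $H$ which is nonzero at $\xi$, vanishes outside $U_\xi$, and clears the poles of all $h\in\mathcal H_\xi$. Form a family consisting of $g_\xi$, the sections $chg_\xi$, and finitely many sections which have no common zero and are smaller than $g_\xi$ at $\xi$. The set where $g_\xi$ is a largest member of its family is a neighborhood of $\xi$, and $|h|<\rho$ there. Finitely many of these sets cover $X^\an$.

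Let $g_1,\dots,g_r$ be the products which have one factor from each of these finitely many families, at least one factor being a $g_\xi$. Attach such a $\xi$ to each $g_l$. At every point the maximum over all products is attained by some $g_l$. So wherever $g_l$ is largest, each of its factors is largest in its family, and $|h|<\rho$ for $h\in\mathcal H_\xi$. By compactness this remains true wherever $g_l$ is close enough to being largest.

For any $q+1$ of the $g_l$, the vectors $(\log|g_l|)$ at points where none of them vanishes form a nowhere dense subset of $\R^{q+1}/\R$. For $k=\R$ this holds because $X(\C)$ is semialgebraic of dimension $2m<q$. In the other cases the sections satisfy a nonzero homogeneous polynomial relation. Two of its terms must have the same absolute value, so the set lies in finitely many hyperplanes. Replace $g_l$ by $c_lg_l^N$, with the numbers $N^{-1}\log|c_l|$ small and in general position. This preserves the property in the last paragraph, and now at most $q$ of the $g_l$ are largest at any point. Put $\ell_l=-\log(|g_l|/\max_j|g_j|)$. By compactness there is an $\varepsilon>0$ such that at each point at most $q$ indices have $\ell_l\le\varepsilon$, and such that $\ell_l\le\varepsilon$ implies $|h|<\rho$ for the functions attached to $g_l$.

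Choose $c'\in k$ with $|c'|=2$, and a multiple $N$ of $q!$ so large that $\delta=N^{-1}\log2$ satisfies $\delta q^2\le\varepsilon$. Define
\[ Y_I=(c')^{|I|}\prod_{l\in I}g_l^{N/|I|}.\]
Fix a point. The largest $Y_I$ are those which minimize $|I|^{-1}(\sum_{l\in I}\ell_l-\delta|I|^2)$. The minimum $\lambda$ is negative, so each member $l$ of a minimizing set has $\ell_l\le\varepsilon$. This gives (2), with $\xi(I)$ the point attached to any $l\in I$. It also shows that two minimizing sets $I$ and $J$ satisfy $|I\cup J|\le q$. The function $\psi(I)=\sum_{l\in I}(\ell_l-\lambda)-\delta|I|^2$ is nonnegative on sets of size at most $q$ and vanishes at $I$ and $J$. So
\[ 0\le\psi(I\cup J)+\psi(I\cap J)-\psi(I)-\psi(J)=-2\delta\,|I\setminus J|\,|J\setminus I|.\]
Hence one of $I$ and $J$ contains the other, and (1) follows by compactness.
\end{Proof}

\subsection{Gluing}

\begin{Proposition}\label{glue}
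There is a constant $\mu_1=\mu_1(d,m)$ such that, for every model of depth $\mu_1$, the map $\Phi_D$ has a nonsingular zero over $k$ for all sufficiently divisible $D$.
\end{Proposition}

\begin{Proof}
Put $N=2qd+2$, $\tau=(N+1)^q$ and $\mu_1=2^q\tau s_0^2$. At each $\xi$ fix $2^q\tau s_0$ disjoint blocks on a common neighborhood $U_\xi$, and apply lemma \ref{peaks} to their functions $h$.

{\em Step 1: assigning blocks.} For each $I$, in order of increasing size, choose $\tau$ of the blocks at $\xi(I)$ which are disjoint from all blocks chosen for proper subsets of $I$. This is possible because the latter involve at most $(2^q-2)\tau s_0$ indices.

Let $\cG$ be the set of formal monomials of degree $N$ in the $Y_I$ whose support is a chain under inclusion. The {\em type} of $G\in\cG$ lists, for each $j\le q$, the exponent of the member of size $j$ in its support. There are at most $\tau$ types, and we label the blocks chosen for each $I$ by types. Give $G$ the block $B_G$ which belongs to the smallest set in its support and is labelled by its type. Write $i_G$, $x^G_i$, $b_G$ and $h_G$ for the data of this block. Monomials of the same type supported on a common chain are equal. Consequently,
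\begin{equation}\label{overlap}
\begin{gathered}
\text{if $G\ne G'$ and $B_G\cap B_{G'}\neq\emptyset$, then $GG'$ is divisible}\\
\text{by some $Y_IY_J$ with $I$ and $J$ incomparable.}
\end{gathered}
\end{equation}
After replacing all the $Y_I$ by a common large power, the expressions
\[ u_G=Gh_G,\qquad Gx_i^G,\qquad z_G=\frac{G}{d\,a_{i_G}(x^G_{i_G})^{d-1}}\]
extend to global sections vanishing wherever $G$ does. By lemma \ref{peaks}(2) we may also arrange that $\sup|u_G|<\rho$.

{\em Step 2: norms.} For each of the finitely many line bundles $E$ which occur below, put $\Gamma(E)=\bigoplus_{j\ge0}H^0(E\otimes H'^j)$. By the Koszul complex of the $Y_I$, this module over the polynomial ring in the $Y_I$ is generated in degrees at most some $c_0$, which depends only on $E$ and $H'$. Fix bases of these graded pieces. For a homogeneous element $y$ let $\|y\|$ be the infimum of $\sum|c_j|$ over all expressions $y=\sum c_jY^{\nu_j}w_j$, where the $Y^{\nu_j}$ are monomials and the $w_j$ are basis vectors. This is a norm on each graded piece. Multiplication by a monomial does not increase it. We have $\|yy'\|\ll\|y\|\|y'\|$ and $\|a_iy\|\ll\|y\|$, uniformly in the degrees.

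A constant multiple of this norm, summed over the degrees, makes $\Gamma(\mathcal O)$ a normed ring. A bounded multiplicative seminorm on it is a point of the affine cone over $X$ at which every $Y_I$ has absolute value at most $1$. So the spectral radius of a homogeneous element $u$ of positive degree is at most $\sup|u|$. It follows that, for some $\theta<1$ and all incomparable $I$ and $J$,
\begin{equation}\label{decay}
\|u_G^j\|\ll\rho^j,\qquad\|(Y_IY_J)^j\|\ll\theta^j.
\end{equation}

Let $n$ be a large integer. Call a section {\em negligible} if its norm is exponentially small in $n$. Let $g=\sum c_jh^j$ be a polynomial of degree at most $l$ with $|c_j|\ll d^{2j}$. Then
\[ G^lg(h_G)=\sum c_ju_G^jG^{l-j},\qquad\|c_ju_G^j\|\ll2^{-j}.\]
We draw three conclusions.
\begin{enumerate}
\item[(a)] The section $G^lg(h_G)$ has bounded norm.
\item[(b)] It is negligible if $c_j=0$ for all $j\le n/2$.
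\item[(c)] If $G$ and $G'$ are as in \eqref{overlap} and $l,l'\ge n/2$, then a product $G^lg(h_G)\cdot G'^{l'}g'(h_{G'})$ is negligible.
\end{enumerate}
For (c), note that each term with $j,j'\le n/4$ is divisible by $(GG')^{\lfloor n/4\rfloor}$. The polynomials we use are built from products of at most $d$ Taylor polynomials of series $(1+h)^{i/d}$ with $|i|\le d$. Their coefficients lie in $d^{-2j}\Z$ and have real absolute value at most $(j+1)^d$, so they satisfy the required bound.

{\em Step 3: an approximate zero.} Let $D$ be given by $H^D=H'^{N(n+1)}$. Let $p$ be the Taylor polynomial of $(1+h)^{1/d}$ of degree $n$. For $i\in B_G$ put
\[ x_{G,i}=\begin{cases}G^np(h_G)\cdot Gx_i^G&\text{if }i=i_G,\\ G^n\cdot Gx_i^G&\text{otherwise.}\end{cases}\]
Let $x_i$ be the sum of the $x_{G,i}$ over the $G$ with $i\in B_G$. By (a), $\|x\|\ll1$. In the expansion of $\Phi_D(x)$, the terms involving two different monomials are negligible by (c). The terms involving only $G$ add up to
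\[ G^db_G\cdot G^{dn}\bigl(p(h_G)^d-1-h_G\bigr),\]
which is negligible by (b). Thus $\Phi_D(x)$ is negligible.

{\em Step 4: the differential.} Let $\Psi$ be the differential of $\Phi_D$ at $x$. Consider an element $w=Y^\nu w_0$ of $W$, where $w_0$ is one of the chosen basis vectors. We claim that $\Psi(y)-w$ is negligible for some $y$ with $\|y\|\ll1$.

Let $r$ be the number of sets $I$, and call $I$ {\em large} if $\nu_I\ge n/r$. If two large sets are incomparable, then $w$ is negligible by \eqref{decay} and we take $y=0$. Otherwise the large sets form a chain. There are then at most $q$ of them, and their exponents sum to at least $(dN-1)n-c_0$. Put $l=\lceil n/2\rceil$ and $l_1=(d-1)n+l+d$. By the choice of $N$, for large $n$ we have
\[ \sum_{I\text{ large}}\lfloor\nu_I/l_1\rfloor\ge\frac{dN-1}{d-1/2}-q-o(1)\ge N.\]
So $G^{l_1}$ divides $Y^\nu$ for some $G\in\cG$. Let $\tilde p$ be the Taylor polynomial of $(1+h)^{(1-d)/d}$ of degree $l$. Let $y$ have the single nonzero component
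\[ y_i=(Y^\nu/G^{l_1})\,w_0\,z_G\cdot G^l\tilde p(h_G),\qquad i=i_G.\]
In $\Psi(y)=d\,a_ix_i^{d-1}y_i$, the terms involving some $x_{G',i}$ with $G'\ne G$ are negligible by (c). The remaining term is
\[ (Y^\nu/G^{l_1})\,w_0\cdot G^{l_1}p(h_G)^{d-1}\tilde p(h_G).\]
By (b) it differs from $w$ by a negligible section. This proves the claim.

{\em Step 5: an exact zero.} By the claim and the definition of the norm, for large $n$ and every $w\in W$ there is a $y$ with $\|y\|\ll\|w\|$ and $\|\Psi(y)-w\|\le\|w\|/2$. Iterating, we can solve $\Psi(y)=w$ with $\|y\|\ll\|w\|$. For $\|x'-x\|\le\varepsilon$ and $\|y\|\le\varepsilon\le1$ we also have
\[ \|\Phi_D(x'+y)-\Phi_D(x')-\Psi(y)\|\ll\varepsilon\|y\|.\]
The implied constants do not depend on $n$, and $\Phi_D(x)$ is negligible. Fix a small $\varepsilon$. Starting from $x$, repeatedly replace $x'$ by $x'-y$, where $\Psi(y)=\Phi_D(x')$. For all $n$ beyond some $n_0$ this converges to a zero within $\varepsilon$ of $x$. The differential there is within $O(\varepsilon)$ of $\Psi$, so it is surjective.
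\end{Proof}

To apply theorem \ref{hasse} we need one value of $D$ which works for all primes.

\begin{Proposition}\label{uniform}
For a model over $\Q$ of depth $\mu_1$, there is an integer $t$ such that $\Phi_D$ has a nonsingular zero over every $\Q_p$ whenever $t!$ divides $D$.
\end{Proposition}

\begin{Proof}
Let $\mathcal P_t$ be the set of primes for which the conclusion holds with a given $t$. These sets increase with $t$. If none of them contains all primes, then their complements lie in a common ultrafilter. So it suffices to show that every ultrafilter $\mathcal U$ contains some $\mathcal P_t$. For principal $\mathcal U$ this is proposition \ref{glue}.

Otherwise the ultraproduct $k_0$ of the $\F_p$ has characteristic $0$, and it is $C_1$ by Chevalley's theorem. Carry out steps 1 and 2 over $k_0((\pi))$, taking the bases in step 2 to be defined over $\Q$. This produces finitely many sections $Y_I$, $u_G$, $Gx_i^G$ and $z_G$. Apart from the combinatorial statement \eqref{overlap}, the rest of the proof uses only the following facts about them.
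\begin{enumerate}
\item The $Y_I$ have no common zero.
\item With $i=i_G$, there are identities
\[ G\sum_{j\in B_G}a_j(Gx_j^G)^d=-u_Ga_i(Gx_i^G)^d,\qquad d\,a_i(Gx_i^G)^{d-1}z_G=G^d.\]
\item The norms of these sections, of the products of two basis vectors, and of the products of a basis vector with an $a_i$ are less than some constant.
\item The estimates \eqref{decay} hold.
\end{enumerate}
The threshold $n_0$ depends only on the combinatorial data and on the constants in (3) and (4). Since the norm is submultiplicative up to a constant, (4) follows from (3) and a bound for one large exponent $j$. A strict upper bound for a norm is witnessed by a single expression $\sum c_jY^{\nu_j}w_j$ in which the $c_j$ have specified valuations. So the existence of such sections, with the same degrees and constants, is a first order sentence about the valued field. By the theorem of Ax and Kochen it holds in $\Q_p$ for a set of primes belonging to $\mathcal U$. For these primes steps 3 to 5 apply with the same $H'$ and $n_0$. Hence this set is contained in some $\mathcal P_t$.
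\end{Proof}

\section{Application to diagonal forms}\label{Application}

\subsection{The local-global principle}

\begin{ProofOf}{Theorem \ref{main}}
We may assume that $m\ge1$. Put $\mu=\max(\mu_0,\mu_1)$ and $C=\mu d^m$. Let $k$ be the ground field. The inequality $\iota(f)\ge C$ is witnessed by finitely many zeros of multiples of subforms, so we may assume that $F/k$ is finitely generated. A purely transcendental extension does not decrease $\iota(f)$ and does not make an anisotropic form isotropic. So we may also assume that the transcendence degree is exactly $m$.

By proposition \ref{model}, $f$ has a model of depth $\mu$. If $k$ is $\R$ or $\Q_p$, then proposition \ref{glue} gives a nonsingular, hence nontrivial, zero of some $\Phi_D$. If $k=\Q$, take $D$ large and sufficiently divisible. By propositions \ref{glue} and \ref{uniform}, $\Phi_D$ has a nonsingular zero over every completion of $\Q$. By theorem \ref{hasse} it has a nontrivial rational zero. In each case the components of this zero are elements of $F$, and they form a zero of $f$.
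\end{ProofOf}

\begin{ProofOf}{Theorem \ref{localglobal} and Corollary \ref{torsion}}
If $f$ is anisotropic, then $\iota(f)<C$, and lemma \ref{semi} gives (1). Under the hypothesis of (2), the theorem of Br\"ocker, Prestel and Becker gives $\iota(f)\ge C$. The form in the corollary is an orthogonal sum of $C$ weakly isotropic binary forms, so it too has $\iota\ge C$.
\end{ProofOf}

\begin{Remark}
Suppose that $d$ is odd or that $F$ is not formally real. Then $-1$ is a sum of $d$-th powers (see \cite{Joly} for the second case), and $\iota(f)$ is the number of variables. In this degenerate case theorem \ref{main} says that every form in $C$ variables is isotropic, which covers the question from \cite{BDS} mentioned in the introduction. For $d=2$, if some multiple of a form of dimension $2l$ is hyperbolic, then $\iota\ge l$. So the $u$-invariant of Elman and Lam is less than $2C(2,m)$.
\end{Remark}

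\subsection{Counter-examples in many variables}
Let $E$ be the elliptic curve $y^2=4x^3+4x^2-12x+5$. This is the curve 37B3 of \cite{Cremona}, and $E(\Q)$ has order $3$. The set $E(\R)$ has two components. The one not containing the origin $O$ is an oval $\Omega$. Since $E(\Q)$ has odd order, $\Omega$ has no rational point. The zeros of $x$ form a closed point $z$ with residue field $\Q(\sqrt5)$. The corresponding real points $(0,\pm\sqrt5)$ lie on $\Omega$, and they are the ends of the arc $\{x\le0\}$.

\medskip
\begin{ProofOf}{Theorem \ref{counter}}
Let $d$ be even and consider
\[ f=\langle1,-a,x,\dots,x\rangle,\qquad a=\frac{x^2+5^{d/2}}{x^2+1},\]
where $x$ is repeated $l$ times. There is a constant $l_0(d)$ such that every totally positive element of every number field is a sum of $l_0(d)$ $d$-th powers \cite{BirchWaring,Ramanujam}. We show that $f$ has the required properties whenever $l>l_0(d)$.

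First we check that $f$ is locally isotropic. The element $a$ is positive in every ordering, which takes care of the real closures. If a valuation is nontrivial on $\Q$, then its henselization contains an imaginary quadratic field, so $\langle x,\dots,x\rangle$ is isotropic. The other valuations come from closed points $w$ of $E$, and by Hensel's lemma we may argue in the residue field. If $\Q(w)$ is totally imaginary, then again $\langle x,\dots,x\rangle$ is isotropic. If $w$ is $O$ or $z$, then $a(w)$ is a nonzero $d$-th power. At the remaining points $a$ and $x$ are units and $a(w)$ is totally positive. By approximation at the real places there is a $u\in\Q(w)$ with $(a(w)-u^d)/x(w)$ totally positive. Writing this element as a sum of $d$-th powers gives a zero.

Now suppose that $u^d-av^d+x\sigma=0$ comes from a nontrivial zero over $F$, where $\sigma$ is a sum of $d$-th powers. The function $a$ has simple zeros, so it is not a $d$-th power, and therefore $\sigma\ne0$. As $\Q(z)$ is real, the order of $x\sigma$ at $z$ is congruent to $1$ modulo $d$. So $v\neq0$, and we may take $v=1$. For the same reason $u$ is regular at $z$ and $u(z)^d=a(z)$, that is, $u(z)=\pm\sqrt5$. Thus $u$ has opposite signs at the two ends of the arc $\{x\le0\}$. On this arc $u^d\ge a>0$, so $u$ has no zero there, and the orders of its poles there have odd sum. On the rest of $\Omega$ we have $u^d\le a$, so there are no further poles. Hence the polar divisor of $u$ has odd degree on $\Omega$.

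On the other hand, every divisor on $E$ defined over $\Q$ is linearly equivalent to one supported on $E(\Q)$, which has degree $0$ on $\Omega$. A principal divisor has even degree on $\Omega$. This is a contradiction.
\end{ProofOf}

\end{document}
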